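\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The sharp Sobolev inequality on Sasakian manifolds]{The sharp Folland-Stein-Sobolev inequality on Sasakian manifolds with nonnegative Tanaka-Webster curvature}
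\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the best constant in the Folland-Stein-Sobolev inequality on every complete noncompact Sasakian manifold $M^{2n+1}$ with nonnegative Tanaka-Webster Ricci curvature. We prove that Carnot-Carath\'eodory balls have an asymptotic volume ratio $\AVR(M)\in[0,1]$ relative to the Heisenberg group $\HH^n$, and that the best constant equals $\AVR(M)^{1/(n+1)}$ times the Jerison-Lee constant. This is the CR counterpart of the sharp Sobolev inequalities of Brendle and Balogh-Krist\'aly. In particular, the Sobolev constant characterizes $\HH^n$ in this class, and a nearly optimal constant controls the topology and the volume of all balls.
\end{abstract}

\maketitle

\begin{center}
\noindent{\it Key Words:} Sasakian manifolds, Folland-Stein-Sobolev inequality, sharp constant, asymptotic volume ratio, Jerison-Lee identity, CR Yamabe problem.

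\medskip

\noindent{\bf AMS subject classification:} 32V20, 46E35, 53C17, 53C25, 35J61
\end{center}

\section{Introduction}

The \emph{CR Yamabe equation} in the Heisenberg group $\HH^n=\CC^n\times\RR$,
\begin{equation}\label{yam}
-\Delta_b u=2n^2u^{\frac{n+2}{n}},
\end{equation}
is the Euler-Lagrange equation of the Folland-Stein-Sobolev inequality \cite{FS}. On a pseudohermitian manifold $(M^{2n+1},\theta,J)$, the best constant in this inequality is
$$
\Sob_\theta(M)=\inf_{0\not\equiv u\in C_c^\infty(M)}\frac{\int_M|\partial u|^2}{\left(\int_M|u|^q\right)^{2/q}},\qquad q:=\frac{2n+2}{n}
$$
(the notation is explained in Section \ref{prel}). Jerison and Lee \cite{JL} computed $\Sob(\HH^n)$ by showing that the positive finite energy solutions of \eqref{yam} are the translates of the \emph{bubbles}
$$
\cU_A(z,t)=\frac{A^{n/2}}{\left|1+A(|z|^2+it)\right|^{n}},\qquad A>0.
$$
Another proof of their inequality was given in \cite{FL}. The energy assumption in the classification has since been removed: see \cite{CLMR} for $n=1$, \cite{CLMR,FV} for partial results when $n\geq2$, and \cite{Li} for the general case, where independent work of J.-H. Li, Y.-L. Liu and X.-N. Ma is also reported.

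Let us recall what is known for a complete noncompact Riemannian manifold $X^m$ with nonnegative Ricci curvature. By the Bishop-Gromov theorem, the asymptotic volume ratio
$$
\AVR(X)=\lim_{R\to\infty}\frac{\vol B^X_R}{\omega_mR^m}\in[0,1]
$$
exists, $\omega_m$ being the volume of the Euclidean unit ball. Ledoux \cite{Led} proved that only $\RR^m$ has the Euclidean Sobolev constant (see also \cite{Xia}). Brendle \cite{Bre} found the sharp isoperimetric inequality in terms of $\AVR(X)$. By symmetrization, Balogh and Krist\'aly \cite{BK} then showed that, for $m\geq 3$, the $L^2$ Sobolev constant is
\begin{equation}\label{riem}
S(X)=\AVR(X)^{2/m}\,S(\RR^m).
\end{equation}
Stability for \eqref{riem} is studied in \cite{NV}, and rigidity for all positive solutions of the critical equation is proved in \cite{HSW}.

In this paper we prove the analogue of \eqref{riem} for complete Sasakian manifolds whose Tanaka-Webster Ricci curvature $\Ric_H$ is nonnegative. The previous results on $\Sob_\theta(M)$ in this class are qualitative. Baudoin and Kim \cite{BKim} showed that $\Sob_\theta(M)>0$ if and only if Carnot-Carath\'eodory balls satisfy $\vol B_R\geq cR^{2n+2}$. Catino, Monticelli, Roncoroni and Wang \cite[Corollary 1.6]{CMRW} showed that the infimum is not attained when $M$ is not flat, assuming $\vol B_R\leq CR^{2n+2}$ if $n\geq2$. Sharp inequalities of other kinds, on closed manifolds, can be found in \cite{W2,MOW,TZ}.

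The Riemannian proofs do not carry over. Already $\HH^n$ satisfies no curvature-dimension condition in the sense of optimal transport \cite{Jui}, and the level sets of a bubble are not dilates of a fixed shape onto which one could symmetrize. Even the existence of an asymptotic volume ratio needs a proof. Our main result is the following.

\begin{theorem}\label{teo1}
Let $(M^{2n+1},\theta,J)$, $n\geq1$, be a complete noncompact Sasakian manifold with $\Ric_H\geq0$. Then the limit
$$
\AVR(M):=\lim_{R\to\infty}\frac{\vol B_R(o)}{\vol B_R^{\HH^n}}
$$
exists, belongs to $[0,1]$ and does not depend on $o\in M$, and
\begin{equation}\label{main}
\Sob_\theta(M)=\AVR(M)^{\frac1{n+1}}\,\Sob(\HH^n).
\end{equation}
In other words, the inequality
$$
\int_M|\partial u|^2\geq\AVR(M)^{\frac1{n+1}}\,\Sob(\HH^n)\left(\int_M|u|^{\frac{2n+2}{n}}\right)^{\frac n{n+1}}
$$
holds for all $u\in L^q(M)$ with $|\partial u|\in L^2(M)$, and it is sharp on each such $M$. If $\AVR(M)>0$ and equality holds for some $u\not\equiv0$, then $M$ is CR isometric to $\HH^n$.
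\end{theorem}

The second result describes the manifolds on which the constant is positive, and reduces its computation to K\"ahler geometry.

\begin{theorem}\label{teo2}
Let $M$ be as in Theorem \ref{teo1}. Then $\AVR(M)>0$ if and only if the Reeb flow is a free and proper action of $\RR$ and its orbit space $X$, a complete K\"ahler manifold with nonnegative Ricci curvature, has $\AVR(X)>0$. In this case $M$ is diffeomorphic to $X\times\RR$ and
$$
\AVR(M)=\AVR(X).
$$
Moreover, $\AVR(M)=1$ if and only if $M$ is CR isometric to $\HH^n$.
\end{theorem}

\begin{remark}
Every complete K\"ahler manifold with nonnegative Ricci curvature and exact K\"ahler form is the orbit space of such an $M$. Products of $\CC^{n-1}$ with smoothed two-dimensional cones give all values $\AVR(M)\in(0,1)$, and the Stenzel metrics \cite{Ste} give nonflat examples with $\Ric_H=0$ and $\AVR(M)>0$ for every $n\geq2$.
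\end{remark}

\begin{remark}
The Bishop comparison theorems of \cite{AL,LL} require, when $n\geq 2$, more than a bound on $\Ric_H$. Volume comparison under $\Ric_H\geq0$ alone is raised as an open question in \cite[Remark 1.4]{CMRW}. Theorems \ref{teo1} and \ref{teo2} give the sharp comparison at infinity, with its equality case. We make no claim about monotonicity at finite radii.
\end{remark}

As a first consequence we obtain CR versions of the theorems of Ledoux and Xia.

\begin{corollary}\label{cor1}
Let $M$ be as in Theorem \ref{teo1}.
\begin{itemize}
\item[i)] If $\Sob_\theta(M)=\Sob(\HH^n)$, then $M$ is CR isometric to $\HH^n$.
\item[ii)] If $\Sob_\theta(M)>0$, then $\pi_1(M)$ has at most $(\Sob(\HH^n)/\Sob_\theta(M))^{n+1}$ elements.
\item[iii)] For every $\sigma>0$ there is $\eps=\eps(n,\sigma)>0$ such that, if $\Sob_\theta(M)\geq(1-\eps)\Sob(\HH^n)$, then $M$ is diffeomorphic to $\RR^{2n+1}$ and
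$$
1-\sigma\leq\frac{\vol B_R(x)}{\vol B_R^{\HH^n}}\leq1+\sigma\qquad\text{for all }x\in M,\ R>0.
$$
\end{itemize}
\end{corollary}

The second concerns the CR Yamabe constant $Y_\theta(M)$. It is defined like $\Sob_\theta(M)$, with the numerator replaced by $\int_M(b_n|\partial u|^2+R_\theta u^2)$, where $R_\theta$ is the Tanaka-Webster scalar curvature and $b_n>0$ is the usual dimensional constant.

\begin{corollary}\label{cor2}
If $M$ is as in Theorem \ref{teo1}, then $Y_\theta(M)\geq\AVR(M)^{\frac1{n+1}}Y(\HH^n)$. If $\Ric_H=0$, then equality holds, and either $M$ is CR isometric to $\HH^n$ or $Y_\theta(M)\leq(1-\eps_n)Y(\HH^n)$, with $\eps_n>0$ depending only on $n$.
\end{corollary}

Both inequalities in \eqref{main} are proved by constructing, on rescalings of $M$, a complex function which imitates $|z|^2+it$. For the lower bound, there is in general no extremal to which the Jerison-Lee identity could be applied. We therefore minimize a quotient with a slowly varying weight, and prove a perturbed identity for the minimizers. A cut-off argument as in \cite{CLMR,FV,CMRW} shows that the Jerison-Lee tensors tend to zero. This determines the distribution of the minimizers up to one factor, and Brendle's inequality on the orbit space bounds that factor below by $\AVR(X)$. The idea of relating almost extremal functions to cones after rescaling appears, in the Riemannian case, in \cite{NV}.

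For the upper bound and the volume asymptotics, Cheeger-Colding theory on $X$ provides a substitute for $|z|^2$. The difficulty is to find $t$, that is, the right primitive of the K\"ahler form. We obtain it from a Hodge decomposition with a Gaussian weight. Both constructions take place on smooth manifolds, and no analysis on limit spaces is needed.

\medskip

\noindent{\bf Organization of the paper.} Section \ref{prel} contains the notation, the perturbed differential identity and the comparison results. In Section \ref{int} we carry out the two constructions. The theorems and corollaries are deduced in Section \ref{proofs}.

\section{Preliminaries}\label{prel}

\subsection{Notations}
We refer to \cite{Lee,BG} for background. A Sasakian manifold is a connected strictly pseudoconvex pseudohermitian manifold $(M^{2n+1},\theta,J)$ with vanishing Webster torsion. The flow $\Phi_s$ of its Reeb field $T$ preserves $\theta$ and $J$. The metric on $H=\ker\theta$ is normalized by $d\theta(V,V')=2\langle JV,V'\rangle$. We call $M$ complete if $g_\theta=\langle\cdot,\cdot\rangle+\theta\otimes\theta$ is complete, and we integrate with respect to the Riemannian measure $\vol$ of $g_\theta$. Other normalizations affect $M$ and $\HH^n$ in the same way, and do not change our statements.

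We write $d$ for the Carnot-Carath\'eodory distance, $B_R(x)$ for its balls and $\nabla$ for the horizontal gradient. Replacing $\theta$ by $\lambda^2\theta$ multiplies $d$ by $\lambda$ and $\vol$ by $\lambda^{2n+2}$. It preserves $\Sob_\theta(M)$ and the condition $\Ric_H\geq0$.

Indices denote Tanaka-Webster derivatives in a unitary frame $\{Z_\alpha\}$ of $T^{1,0}$, the index $0$ refers to $T$, and repeated indices are summed. For real $f$,
$$
|\partial f|^2=f_\alpha f_{\bar\alpha}=\tfrac12|\nabla f|^2,\qquad\Delta_bf=f_{\alpha\bar\alpha}+f_{\bar\alpha\alpha}=\dv\nabla f .
$$
Differentiation along $T$ commutes with all covariant derivatives, and
\begin{equation}\label{comm}
\begin{gathered}
f_{\alpha\beta}=f_{\beta\alpha},\qquad f_{\alpha\bar\beta}-f_{\bar\beta\alpha}=2i\delta_{\alpha\bar\beta}f_0,\qquad f_{\alpha\bar\beta\bar\gamma}=f_{\alpha\bar\gamma\bar\beta},\\
f_{\alpha\beta\bar\alpha}=f_{\alpha\bar\alpha\beta}+2if_{0\beta}+R_{\beta\bar\gamma}f_\gamma .
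\end{gathered}
\end{equation}

On $\HH^n$ we have $Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t$ and $T=\partial_t$. The orbit space of $T$ is $\CC^n$ with the metric $2|dz|^2$. The function $w=\rho+it$, where $\rho=|z|^2$, satisfies
\begin{equation}\label{model}
w_\alpha=0,\qquad|\partial\rho|^2=\rho,\qquad w_0=i .
\end{equation}
The first equation means $t_\alpha=i\rho_\alpha$, that is, $\nabla t=-J\nabla\rho$. Hence, for a real function $F(\rho,t)$,
$$
|\partial F(w)|^2=\Gamma(F)(w),\qquad\Gamma(F):=\rho\,(F_\rho^2+F_t^2).
$$
The image $\mu_0$ of $\vol$ under $w$ is a constant multiple of $\rho^{n-1}d\rho\,dt$ on $\{\rho\geq0\}\subset\CC$. We also regard $\cU_A$ as a function of $w$. It solves \eqref{yam} and is extremal by \cite{JL}, so
\begin{equation}\label{SH}
\Sob(\HH^n)=n^2\mathcal E_n^{\frac1{n+1}},\qquad\mathcal E_n:=\int\cU_A^q\,d\mu_0\quad\text{for every }A>0 .
\end{equation}

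\subsection{A differential identity with a variable coefficient}
Let $k=e^\kappa$ be smooth, and let $u=e^{nf}$ be a smooth positive solution of
\begin{equation}\label{eqk}
-\Delta_bu=2n^2k\,u^{\frac{n+2}n}.
\end{equation}
Set
$$
h=ke^{2f},\qquad P=|\partial f|^2+h,\qquad g=P-if_0 .
$$
Then \eqref{eqk} reads $f_{\alpha\bar\alpha}=-ng$. Following \cite{JL}, define
\begin{gather*}
D_{\alpha\beta}=f_{\alpha\beta}-2f_\alpha f_\beta,\qquad E_{\alpha\bar\beta}=f_{\alpha\bar\beta}+g\delta_{\alpha\bar\beta},\\
D_\alpha=D_{\alpha\beta}f_{\bar\beta},\qquad E_\alpha=E_{\alpha\bar\beta}f_\beta,\qquad G_\alpha=if_{0\alpha}+gf_\alpha,\\
V_\alpha=(P-2if_0)D_\alpha+(P+2if_0)E_\alpha-3if_0G_\alpha,
\end{gather*}
and put
$$
\cQ=h\left(|D_{\alpha\beta}|^2+|E_{\alpha\bar\beta}|^2\right)+|G_\alpha|^2+|G_\alpha+D_\alpha|^2+|G_\alpha-E_\alpha|^2 .
$$
The tensor $E_{\alpha\bar\beta}$ is Hermitian and trace-free, and $|V_\alpha|\leq C|g|\sqrt{\cQ}$. For constant $k$, the computation below is the identity of Jerison and Lee in its Sasakian form \cite{JL,W2,MOW,CMRW}. What matters here is that a variable $k$ enters only through first derivatives.

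\begin{proposition}\label{JLk}
If $\Ric_H\geq0$, then
$$
e^{-2(n-1)f}\re\left(e^{2(n-1)f}V_\alpha\right)_{\bar\alpha}\geq\cQ-C_n\,h\left(|\partial\kappa|\big(\sqrt{\cQ}+|g|^{3/2}\big)+|\kappa_0||g|\right).
$$
\end{proposition}

\begin{proof}
From \eqref{comm} and $h_\alpha=2hf_\alpha+h\kappa_\alpha$ we get
\begin{equation}\label{dP}
P_\alpha=D_\alpha+E_\alpha+gf_\alpha+h\kappa_\alpha,\qquad if_{0\alpha}=G_\alpha-gf_\alpha,
\end{equation}
and therefore
\begin{equation}\label{dg}
\begin{aligned}
g_\alpha&=D_\alpha+E_\alpha-G_\alpha+2gf_\alpha+h\kappa_\alpha,\\
\bar g_\alpha&=D_\alpha+E_\alpha+G_\alpha+h\kappa_\alpha .
\end{aligned}
\end{equation}
Using \eqref{comm} again,
\begin{align*}
D_{\alpha\beta,\bar\alpha}&=-nD_\beta-(n+2)(E_\beta-G_\beta)-nh\kappa_\beta+R_{\beta\bar\gamma}f_\gamma,\\
E_{\alpha\bar\beta,\bar\alpha}&=(1-n)g_{\bar\beta},\qquad\quad G_{\alpha,\bar\alpha}=-ing_0+g_{\bar\alpha}f_\alpha-ng^2 .
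\end{align*}
Let $\mathsf D,\mathsf E,\mathsf G,\mathsf K$ be the contractions of $D_\alpha,E_\alpha,G_\alpha,h\kappa_\alpha$ with $f_{\bar\alpha}$, and let $\mathsf R=R_{\beta\bar\gamma}f_\gamma f_{\bar\beta}\geq0$. The number $\mathsf E$ is real, and $P_0=2\im\mathsf G+2Pf_0+h\kappa_0$. Hence
\begin{align*}
D_{\alpha,\bar\alpha}+2(n-1)\mathsf D&=|D_{\alpha\beta}|^2+\mathsf R+n\mathsf D-(n+2)(\mathsf E-\mathsf G)-n\mathsf K,\\
E_{\alpha,\bar\alpha}+2(n-1)\mathsf E&=|E_{\alpha\bar\beta}|^2+(1-n)\overline{(\mathsf D-\mathsf E+\mathsf G+\mathsf K)},\\
\im\left(G_{\alpha,\bar\alpha}+2(n-1)\mathsf G\right)&=-\im(\mathsf D+3\mathsf G+\mathsf K)-nh\kappa_0 .
\end{align*}
Multiply these by $P-2if_0$, $P+2if_0$ and $3f_0$ respectively, add, and take real parts. With $\mathsf L=\mathsf D-3\mathsf E+3\mathsf G$, the result is
$$
P\left(|D_{\alpha\beta}|^2+|E_{\alpha\bar\beta}|^2+\mathsf R\right)+\re(\bar g\,\mathsf L)+\mathcal R,
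$$
where $\mathcal R=(1-2n)\re[(P-2if_0)\mathsf K]-3f_0\im\mathsf K-3nhf_0\kappa_0$. By \eqref{dP}, the terms in which the derivative falls on the coefficients $P$ and $f_0$ of $V_\alpha$ contribute
$$
|D_\alpha+E_\alpha|^2+3|G_\alpha|^2+\re\left[2\overline{G_\alpha}(D_\alpha-E_\alpha)-\bar g\,\mathsf L+h\kappa_{\bar\alpha}(D_\alpha+E_\alpha)\right].
$$
The left-hand side of the claimed inequality is the sum of the last two displays, in which $\mathsf L$ cancels. Since $|\partial f|^2(|D_{\alpha\beta}|^2+|E_{\alpha\bar\beta}|^2)\geq|D_\alpha|^2+|E_\alpha|^2$, the terms without derivatives of $\kappa$ add up to at least $\cQ$. The others are bounded as stated, because $|\partial f|^2\leq|g|$.
\end{proof}

\subsection{Comparison results and applications}
We use the following known results.

\begin{theorem}[\cite{BBG}]\label{BBG}
On a complete Sasakian manifold with $\Ric_H\geq0$, all balls satisfy
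$$
\vol B_{2R}\leq C_n\vol B_R,\qquad\int_{B_R}|v-v_{B_R}|^2\leq C_nR^2\int_{B_R}|\nabla v|^2,
$$
where $v_{B_R}$ is the mean of $v$ on $B_R$.
\end{theorem}

\begin{theorem}[\cite{Bre}]\label{Bre}
Let $X^{2n}$ be a complete noncompact Riemannian manifold with $\Ric\geq0$. Every compactly supported Lipschitz function $v$ satisfies
$$
\int_X|\nabla v|\geq2n\left(\omega_{2n}\AVR(X)\right)^{\frac1{2n}}\|v\|_{L^{2n/(2n-1)}(X)} .
$$
\end{theorem}

\begin{theorem}[\cite{CC}; for (1) see also {\cite[Section 6]{CJN}}]\label{CC}\
\begin{enumerate}
\item Let $(X_j^{2n},o_j)$ be complete with $\Ric\geq0$, let $r$ be the distance from $o_j$, and suppose that $\vol B_R(o_j)\to\nu\,\omega_{2n}R^{2n}$ for all $R>0$, with $\nu>0$. For each $\Lambda>0$ and large $j$ there are smooth functions $\rho_j$ on $B_{2\Lambda}(o_j)$ such that $\Delta\rho_j=2n$, $\sup|\rho_j-r^2/2|\to0$ and
$$
\int_{B_{2\Lambda}(o_j)}\left(|\Hess\rho_j-g_{X_j}|^2+\left||\nabla\rho_j|^2-2\rho_j\right|\right)\to0 .
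$$
\item (Segment inequality) In a complete Riemannian $m$-manifold with $\Ric\geq-\Lambda$, let $A_1,A_2\subset B_R(o)$ be nonempty open sets and let $e\geq0$ be continuous. Then some minimizing geodesic $\gamma$ from a point of $A_1$ to a point of $A_2$ satisfies
$$
\int_\gamma e\leq\frac{C(m,\Lambda,R)}{\min\{\vol A_1,\vol A_2\}}\int_{B_{2R}(o)}e .
$$
\end{enumerate}
\end{theorem}

Suppose that the Reeb flow of a complete Sasakian manifold is free and proper. Then the projection $\pi:M\to X$ onto the orbit space is a trivial principal $\RR$-bundle and a Riemannian submersion. The base is a complete K\"ahler manifold with Ricci curvature $\Ric_H$, and $d\theta=\pi^*\Omega$ with $\Omega=2\langle J\cdot,\cdot\rangle$. In a trivialization, $M=X\times\RR$, $T=\partial_s$, and $\vol$ is the product measure. We identify $\Phi$-invariant functions and horizontal tensors on $M$ with objects on $X$.

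The next lemma uses Riemannian approximations of $d$, as do the comparison theorems of \cite{BGKT}.

\begin{lemma}\label{vol}
Let $M$ be a complete noncompact Sasakian manifold with $\Ric_H\geq0$. For all $x$ and $R$,
\begin{equation}\label{twosided}
c_n\Sob_\theta(M)^{n+1}R^{2n+2}\leq\vol B_R(x)\leq C_nR^{2n+2}.
\end{equation}
Moreover, $\vol B_R(x)=o(R^{2n+2})$ as $R\to\infty$, unless the Reeb flow is free and proper and $\AVR(X)>0$.
\end{lemma}

\begin{proof}
For the first inequality, test the Sobolev quotient with $(R-d(x,\cdot))_+$ and use doubling.

The Ricci tensor of $g_\theta$ is $\Ric_H-2g_\theta$ on $H$ and $2n$ on $T$, with no mixed terms \cite{BG}. So the metric
$$
g_\eps:=\langle\cdot,\cdot\rangle+\eps^2\theta\otimes\theta=\eps^{-2}g_{\eps^2\theta}
$$
has Ricci curvature at least $-2\eps^2$. Its measure is $\eps\vol$, and its balls satisfy $B^\eps_R\supset B_R$. Taking $\eps=1/R$, the Bishop-Gromov theorem gives, for $0<r\leq R$,
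\begin{equation}\label{bishop}
\vol B^{1/R}_{6R}(x)\leq C_nR^{2n+2},\qquad\vol B_R(x)\leq C_n\Big(\frac Rr\Big)^{2n+1}\vol B^{1/R}_r(x).
\end{equation}
This completes the proof of \eqref{twosided}.

Sliding a curve along the Reeb flow makes it horizontal without changing its horizontal length. Hence $B_r^{1/R}(x)\subset\bigcup_{|s|\leq rR}\Phi_s(B_r(x))$. The isometry group of $g_\theta$ is a Lie group acting properly, and a one-parameter subgroup is either relatively compact or a closed embedded copy of $\RR$. In the first case the union above stays in a compact set independent of $R$, so $\vol B_R(x)=O(R^{2n+1})$. In the second case the flow is proper, hence free, and the union has volume at most $(2rR+C(x,r))\vol B^X_r(\pi x)$. Then \eqref{bishop} yields
$$
\limsup_{R\to\infty}\frac{\vol B_R(x)}{R^{2n+2}}\leq C_n\frac{\vol B_r^X(\pi x)}{r^{2n}},
$$
and we let $r\to\infty$.
\end{proof}

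By \eqref{twosided}, the usual cut-off functions have gradients bounded in $L^{2n+2}$. It follows that $C_c^\infty(M)$ is dense in $\mathcal D^{1,2}(M)=\{u\in L^q:|\partial u|\in L^2\}$.

For $a>0$, let $\cM(a)$ be the class of complete Sasakian $(2n+1)$-manifolds with $\Ric_H\geq0$, free and proper Reeb flow, and $\AVR(X)\geq a$. This class is invariant under rescaling. Unless otherwise indicated, the constants $c,C$ below depend only on $n$ and $a$.

\begin{lemma}\label{class}
Let $M\in\cM(a)$.
\begin{itemize}
\item[i)] $\Sob_\theta(M)\geq c$, and hence $\vol B_R(x)\geq cR^{2n+2}$ for all $x,R$.
\item[ii)] $d(x,\Phi_sx)\leq C|s|^{1/2}$ for all $x,s$.
\item[iii)] On $\pi^{-1}(B^X_\Lambda)$, where $B^X_\Lambda\subset X$ is any ball of radius $\Lambda$, there is a Lipschitz function $\hat t$ with $T\hat t=1$ and $|\nabla\hat t|\leq C\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $v\in C_c^\infty(X\times\RR)$ and let $v^\tau=\hat v(\cdot,\tau)e^{i\tau s}$ be its Fourier components in $s$. Integration by parts and \eqref{comm} give $\int_X(|v^\tau_\alpha|^2-|v^\tau_{\bar\alpha}|^2)=2n\tau\int_X|v^\tau|^2$, so
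\begin{equation}\label{landau}
2n|\tau|\int_X|v^\tau|^2\leq\int_X|\nabla v^\tau|^2 .
\end{equation}
Theorem \ref{Bre} implies the Nash inequality on $X$. Applied to $|v^\tau|$, it gives
$$
\int_X|v^\tau|^2\leq r^2\int_X|\nabla v^\tau|^2+Cr^{-2n}\|v\|_{L^1(M)}^2\qquad\text{for all }r>0 .
$$
Integrate this over $|\tau|\leq r^{-2}$, and use \eqref{landau} for the remaining frequencies. We obtain $\|v\|_2^2\leq r^2\|\nabla v\|_2^2+Cr^{-2n-2}\|v\|_1^2$ for all $r>0$. This Nash inequality on $M$ is equivalent to the Sobolev inequality \cite{BCLS}.

ii) By \eqref{landau} and Plancherel's theorem, $\|v\circ\Phi_s-v\|_2^2\leq|s|\,\|\nabla v\|_2^2$. Take $v=(R-d(x,\cdot))_+$ with $2R=d(x,\Phi_sx)$. Then $v\cdot(v\circ\Phi_s)=0$, so $R^2\vol B_{R/2}(x)\leq2|s|\vol B_R(x)$. Now use doubling.

iii) Let $d_1$ be the distance of $g_\theta$. We claim that $d_1(x,\Phi_sx)\leq4$ implies $|s|\leq C$. We may assume $s=R^2\geq1$. Every $\sigma\in[0,R^3]$ can be written as $ls+\sigma'$, with $0\leq l\leq R$ an integer and $0\leq\sigma'\leq R^2$. Hence $\Phi_\sigma x$ lies within $g_{1/R}$-distance $5R$ of $x$. Lifting geodesics of $X$ horizontally, we see that $B^{1/R}_{6R}(x)$ contains a fibre segment of length $R^3$ over each point of $B_R^X(\pi x)$. By \eqref{bishop}, $a\,\omega_{2n}R^{2n+3}\leq C_nR^{2n+2}$, which proves the claim.

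By scaling we may take $\Lambda=1$. Let $o$ lie over the centre of the ball, let $\psi=(2-d_1(o,\cdot))_+$, and set
$$
\hat t(y)=-\frac{\int_\RR s\,\psi(\Phi_sy)\,ds}{\int_\RR\psi(\Phi_sy)\,ds}.
$$
Then $\hat t\circ\Phi_s=\hat t+s$. Every fibre over $B_1^X$ meets $\{d_1(o,\cdot)<1\}$, so it suffices to bound $\nabla\hat t$ on that set. There the denominator is at least $1$ and, by the claim, both integrals extend only over $|s|\leq C$. Since $\psi$ is $1$-Lipschitz, $|\nabla\hat t|\leq C$.
\end{proof}

\begin{lemma}\label{local}
Let $M\in\cM(a)$ and let $u>0$ solve \eqref{eqk} with $k\leq1$.
\begin{itemize}
\item[i)] There is $\eps_0=\eps_0(n,a)>0$ such that $\int_{B_R(x)}u^q\leq\eps_0$ implies
$$
\sup_{B_{R/2}(x)}u\leq CR^{-n}\|u\|_{L^q(B_R(x))}.
$$
\item[ii)] If $u\leq\Lambda R^{-n}$ on $B_R(x)$, then $\sup_{B_{R/2}(x)}u\leq C_\Lambda\inf_{B_{R/2}(x)}u$. If in addition $R|\nabla\kappa|+R^2|\kappa_0|\leq1$ on $B_R(x)$, then $|g(x)|\leq C_\Lambda R^{-2}$.
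\end{itemize}
\end{lemma}

\begin{proof}
Part i) and the Harnack inequality are the standard conclusions of Moser's iteration, which uses only the Sobolev, doubling and Poincar\'e inequalities (see \cite{SC}).

For the last assertion take $R=1$, and let constants depend on $\Lambda$. The equation gives
$$
|\Delta_bu|\leq Cu,\qquad|\nabla\Delta_bu|\leq C(u+|\nabla u|),\qquad|\Delta_bu_0|\leq C(u+|u_0|).
$$
The Bochner formula \cite{Gre} and $\Ric_H\geq0$ give
$$
\tfrac12\Delta_b|\nabla u|^2\geq\langle\nabla u,\nabla\Delta_bu\rangle-C|\nabla u||\nabla u_0|,
$$
while $\frac12\Delta_bu_0^2=|\nabla u_0|^2+u_0\Delta_bu_0$. Hence $N=u^2+|\nabla u|^2+u_0^2$ satisfies $\Delta_bN\geq-CN$, and the mean value inequality gives $N(x)\leq C\int_{B_{1/4}(x)}N$.

Let $\eta$ be a cut-off function for $B_{1/4}(x)\subset B_{1/2}(x)$, and let $I=\int_{B_{1/2}(x)}u^2$. The Caccioppoli inequalities for $u$ and $u_0$ read
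$$
\int\eta^2|\nabla u|^2\leq CI,\qquad\int\eta^6|\nabla u_0|^2\leq C\int\eta^4u_0^2+CI .
$$
Since $2in\,u_0=u_{\alpha\bar\alpha}-u_{\bar\alpha\alpha}$, integration by parts yields
$$
\int\eta^4u_0^2\leq C\int\left(\eta^4|\nabla u_0|+\eta^3|u_0|\right)|\nabla u|\leq C\left(\int\eta^4u_0^2+I\right)^{1/2}I^{1/2}.
$$
Thus $N(x)\leq CI$, and $I\leq Cu(x)^2$ by the Harnack inequality. This bounds $|\partial f|$ and $|f_0|$ at $x$, and hence $|g(x)|$.
\end{proof}

\section{Integral estimates}\label{int}

In this section $M_j\in\cM(a)$ is a sequence with $a$ fixed. We usually drop the index $j$, and we pass to subsequences without relabelling.

\subsection{Almost solutions of the CR Yamabe equation}
The lower bound in \eqref{main} rests on the following estimate.

\begin{proposition}\label{energy}
Let $u_j>0$ solve \eqref{eqk} on $M_j$ with coefficient $k_j=e^{\kappa_j}\leq1$. Suppose that $\int_{M_j}u_j^q$ is bounded and that, for some $x_j\in M_j$,
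$$
u_j\leq u_j(x_j)=1,\qquad k_j(x_j)\to1,\qquad\sup_{M_j}\left(|\nabla\kappa_j|+|T\kappa_j|\right)\to0 .
$$
Then $\displaystyle\liminf_{j\to\infty}\int_{M_j}k_ju_j^q\geq a\,\mathcal E_n$.
\end{proposition}

We keep these hypotheses throughout the subsection, starting from a subsequence which realizes the lower limit. Write $B_R=B_R(x_j)$ and $d=d(x_j,\cdot)$. Here $o(1)$ denotes a quantity which tends to zero in $L^2(B_R)$ for every fixed $R$, and \emph{locally bounded} means bounded on each $B_R$ uniformly in $j$. By Lemma \ref{local}, $|g|\leq C$ on $M_j$ for large $j$. Hence $\partial f$ and $f$ are locally bounded. Also $k\to1$ uniformly on each $B_R$.

\begin{lemma}\label{Qzero}
There is $R_0$ such that, for each $R>R_0$ and all large $j$,
\begin{equation}\label{decay}
e^{2f}+|g|\leq Cd^{-2}\qquad\text{on }B_R\setminus B_{R_0}.
\end{equation}
Moreover, $\sqrt{\cQ}=o(1)$.
\end{lemma}

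\begin{proof}
We may assume that $\lim_j\int_{B_R}u^q$ exists for every integer $R$. These limits are increasing in $R$ and bounded. So there is $R_0$ such that $\int_{B_{2R}\setminus B_{R_0/2}}u^q\leq\eps_0$ for each $R$ and all large $j$. Both parts of Lemma \ref{local}, applied at scale comparable to $d$, now give \eqref{decay}.

Let $R>2R_0$ and let $\eta$ be a cut-off function for $B_{R/2}\subset B_R$ with $|\nabla\eta|\leq2/R$. Multiply the inequality of Proposition \ref{JLk} by $\eta^2e^{2(n-1)f}$ and integrate by parts. Using $|V_\alpha|\leq C|g|\sqrt\cQ$, Young's inequality and the hypothesis on $\kappa$, we get
\begin{align*}
\limsup_j\int\eta^2e^{2(n-1)f}\cQ&\leq\frac C{R^2}\limsup_j\int_{B_R\setminus B_{R/2}}e^{2(n-1)f}|g|^2\\
&\leq CR^{-2}R^{-2(n-1)}R^{-4}R^{2n+2}=CR^{-2}.
\end{align*}
Since $f$ is locally bounded, the conclusion follows on letting $R\to\infty$.
\end{proof}

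We now extract from $u$ an approximate solution of \eqref{model}.

\begin{lemma}\label{coord}
There are constants $A,\nu>0$ and locally bounded smooth functions $w=\rho+it$ on $M_j$, with $\rho\geq0$, such that:
\begin{itemize}
\item[i)] $w_\alpha=o(1)$, $|\partial\rho|=\sqrt\rho+o(1)$ and $u=\cU_A(w)+o(1)$;
\item[ii)] $w\circ\Phi_s=w+is+o(1)$, uniformly for bounded $s$;
\item[iii)] for each compact $K\subset\CC$ there is $R_K$ such that
$$
\vol\left((B_R\setminus B_{R_K})\cap w^{-1}(K)\right)\to0\qquad\text{for every }R>R_K;
$$
\item[iv)] $\int_{B_R}F(w)\to\nu\int F\,d\mu_0$ for $R\geq R_K$ and $F$ continuous with support in $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $W=ge^{-2f}$ and $\Psi=W\bar g=|W|^2e^{2f}$. By \eqref{dg} and Lemma \ref{Qzero},
\begin{equation}\label{dW}
W_\alpha=o(1),\qquad W_{\bar\alpha}=-2Wf_{\bar\alpha}+o(1),
\end{equation}
and so $\Psi_\alpha=o(1)$. The function $\Psi$ is locally bounded and $\Psi\geq k^2e^{2f}$. By the Poincar\'e inequality and the lower volume bound, $\Psi=A+o(1)$ for a constant $A>0$. Define
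$$
w=\frac{W-k}A,\qquad\text{so that}\qquad\rho=\frac{e^{-2f}|\partial f|^2}A\geq0 .
$$
Let $Y_{\bar\alpha}=-Wf_{\bar\alpha}/A$. From \eqref{dW} and $f_{\bar\alpha\alpha}=-n\bar g$ we find
\begin{equation}\label{dw}
\begin{gathered}
w_\alpha=o(1),\qquad w_{\bar\alpha}=2Y_{\bar\alpha}+o(1),\\
|Y_{\bar\alpha}|^2=\frac{\Psi\rho}A,\qquad Y_{\bar\alpha,\alpha}=\frac{n\Psi-W_\alpha f_{\bar\alpha}}A=n+o(1).
\end{gathered}
\end{equation}
In particular $\rho_{\bar\alpha}=Y_{\bar\alpha}+o(1)$. Together with the identity $\Psi e^{-2f}=|k+Aw|^2$, this proves i). The same identity and \eqref{decay} prove iii).

By \eqref{comm} and \eqref{dw},
$$
w_0-i=\frac{w_{\alpha\bar\alpha}-w_{\bar\alpha\alpha}}{2in}-i=b+\dv B,
$$
where the function $b$ and the complex horizontal field $B$ are $o(1)$. The flow preserves the structure and, by Lemma \ref{class}, moves points a bounded distance in bounded time. Hence
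$$
\xi:=w\circ\Phi_s-w-is=\int_0^s(w_0-i)\circ\Phi_\sigma\,d\sigma
$$
has a representation of the same form. Moreover, $\xi$ and $\nabla\xi$ are bounded in each $L^2(B_R)$ by \eqref{dw}. Testing the representation with $\eta\bar\xi$, where $\eta$ is a cut-off function, gives $\int\eta|\xi|^2\to0$. This is ii).

By iii), the limits in iv) exist along a subsequence and define a Radon measure $\mu$ supported in $\{\rho\geq0\}$. It is nonzero, because $w$ is bounded on $B_1$ and $\vol B_1\geq c$. Let $F$ be real, smooth and supported in $K$, and let $\eta$ be a cut-off function equal to $1$ on $B_{R_K}$. Since $(F(w))_\alpha=(F_\rho+iF_t)\rho_\alpha+o(1)$, passing to the limit in $\int(\eta F(w)Y_{\bar\alpha})_\alpha=0$ gives
$$
\int(nF+\rho F_\rho)\,d\mu=0,\qquad\int\rho F_t\,d\mu=0 .
$$
On $\{\rho>0\}$ these equations force $\mu$ to be a constant multiple of $\rho^{n-1}d\rho\,dt$. Taking $F=\chi(\rho/\sigma)\zeta(t)$ with $\chi(0)=1$ in the first one, and letting $\sigma\to0$, shows that $\mu(\{\rho=0\})=0$. Hence $\mu=\nu\mu_0$ with $\nu>0$.
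\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
By parts i) and iv) of Lemma \ref{coord}, we have $\liminf\int ku^q\geq\nu\mathcal E_n$. It remains to prove that $\nu\geq a$.

Let $F(\rho,t)=\chi(\rho)\zeta(t/L)/L$, where $\chi\in C_c^\infty(\RR)$ and $\zeta\in C_c^\infty(-1,1)$ are nonnegative and $\int\zeta=1$. Let $K$ be the support of $F$. By Lemma \ref{class}, there is a cut-off function $\eta$, with support in a ball of fixed radius, which equals $1$ on $\Phi_s(B_{R_K})$ for all $|s|\leq2L$. Put $U=\eta F(w)$, and define a compactly supported Lipschitz function on $X_j$ by
$$
v(\pi y)=\int_\RR U(\Phi_sy)\,ds .
$$
Let $\tilde\chi(z)=\chi(|z|^2)$. By Lemma \ref{coord},
\begin{align*}
\limsup_j\int_{X_j}|\nabla v|&\leq\lim_j\int_{M_j}|\nabla U|=\nu\int\sqrt{2\Gamma(F)}\,d\mu_0\\
&\leq\nu\int_{\CC^n}|\nabla\tilde\chi|+O(L^{-1}).
\end{align*}
On $B_{R_K}\cap w^{-1}(K)$, part ii) of the lemma gives
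$$
v\circ\pi\geq\int_{-2L}^{2L}F(w\circ\Phi_s)\,ds=\chi(\rho)+o(1).
$$
Therefore, with $m=\frac{2n}{2n-1}$,
$$
\liminf_j\int_{X_j}v^m=\liminf_j\int_{M_j}U\,(v\circ\pi)^{m-1}\geq\nu\int F\chi^{m-1}d\mu_0=\nu\int_{\CC^n}\tilde\chi^m .
$$
Apply Theorem \ref{Bre} to $v$, and let $j\to\infty$ and then $L\to\infty$. We obtain
$$
\nu^{\frac1{2n}}\int_{\CC^n}|\nabla\tilde\chi|\geq2n\,(\omega_{2n}a)^{\frac1{2n}}\|\tilde\chi\|_{L^m(\CC^n)} .
$$
Letting $\tilde\chi$ approximate the characteristic function of a ball gives $\nu\geq a$.
\end{proof}

\subsection{Manifolds over almost cones}
We now fix points $o_j\in M_j$. Balls $B^X_R\subset X_j$ are centred at $\pi o_j$, and $r$ is the distance from $\pi o_j$.

\begin{proposition}\label{cone}
Suppose that $\vol B_R^X\to\nu\,\omega_{2n}R^{2n}$ for every $R>0$. Then
$$
\limsup_{j\to\infty}\Sob_{\theta_j}(M_j)\leq\nu^{\frac1{n+1}}\Sob(\HH^n),\qquad\vol B_1(o_j)\to\nu\vol B_1^{\HH^n}.
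$$
\end{proposition}

Again the main step is to solve \eqref{model} approximately.

\begin{lemma}\label{gauge}
Under the hypothesis of Proposition \ref{cone}, there are radii $\Lambda_j\to\infty$ and smooth functions $\rho$ on $B^X_{\Lambda_j}$ and $t$ on $\pi^{-1}(B^X_{\Lambda_j})$ with $\Delta\rho=2n$, $Tt=1$ and $t(o_j)=0$, such that for every $R$
\begin{gather*}
\limsup_j\sup_{B_R^X}\left(|\nabla\rho|+|\nabla t|\right)<\infty,\qquad\sup_{B_R^X}|\rho-r^2/2|\to0,\\
\int_{B_R^X}\left(\left||\nabla\rho|^2-2\rho\right|+|\nabla t+J\nabla\rho|^2\right)\to0 .
\end{gather*}
\end{lemma}

\begin{proof}
Fix $\Lambda\geq1$. Take $\rho$ from Theorem \ref{CC} and $\hat t$ from Lemma \ref{class}. Since $\rho-ns^2$ is harmonic on the Riemannian product $B^X_{2\Lambda}\times\RR$, the Cheng-Yau estimate gives $|\nabla\rho|\leq C_R$ on $B_R^X$ for $R\leq\Lambda$ and large $j$.

If $Tt=1$, then $\beta=dt-\theta$ is a one-form on $X$, dual to $\nabla t$, with $d\beta=-\Omega$. Among the functions $t=\hat t+\psi\circ\pi$ with $\psi\in H^1_0(B_\Lambda^X)$, choose the one which minimizes $\int_{B^X_\Lambda}|\beta|^2e^{-\rho}$. By elliptic regularity $t$ is smooth, and for large $j$
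\begin{equation}\label{beta}
d\beta=-\Omega,\qquad\dv\beta=\beta(\nabla\rho),\qquad\int_{B_\Lambda^X}|\beta|^2e^{-\rho}\leq C\Lambda^2 .
\end{equation}
The last bound follows from $|\nabla\hat t|\leq C\Lambda$, $\rho\geq r^2/2-1$ and Bishop's inequality.

Since $\Omega$ is parallel, Bochner's formula gives $\frac12\Delta|\beta|^2\geq|\nabla\beta|^2+\langle\beta,d\dv\beta\rangle$. Let $2R\leq\Lambda$ and multiply by $\eta^2|\beta|^{2l-2}$, where $l\geq1$ and $\eta$ is supported in $B_{2R}^X$. Integrate by parts, also in the last term, and use $|\dv\beta|\leq C_R|\beta|$. This gives
$$
\int\left|\nabla(\eta|\beta|^l)\right|^2\leq C_R\,l^4\int(\eta^2+|\nabla\eta|^2)|\beta|^{2l}.
$$
By Moser's iteration on $X_j$,
\begin{equation}\label{supbeta}
\sup_{B_R^X}|\beta|\leq C_R\|\beta\|_{L^2(B^X_{2R})} .
\end{equation}

Now let $\gamma=\beta-d\rho\circ J$, the form dual to $\nabla t+J\nabla\rho$. Since $J$ is parallel, $d\rho\circ J$ is divergence-free and
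$$
d(d\rho\circ J)(V,V')=\Hess\rho(V,JV')-\Hess\rho(V',JV).
$$
The right-hand side equals $-\Omega(V,V')$ if $\Hess\rho$ is replaced by $g_X$. Also $(d\rho\circ J)(\nabla\rho)=0$. So \eqref{beta} gives
$$
\dv(e^{-\rho}\gamma)=0,\qquad|d\gamma|\leq C|\Hess\rho-g_X|,\qquad\int_{B_\Lambda^X}|\gamma|^2e^{-\rho}\leq C\Lambda^2 .
$$
For a compactly supported one-form $\xi$, the weighted Bochner identity reads
$$
\int\left(|\nabla\xi|^2+(\Ric+\Hess\rho)(\xi,\xi)\right)e^{-\rho}=\int\left(|d\xi|^2+|e^\rho\dv(e^{-\rho}\xi)|^2\right)e^{-\rho}.
$$
Take $\xi=\eta\gamma$ with $\eta=(e^{-r/2}-e^{-\Lambda/4})_+$. By \eqref{supbeta}, $\gamma$ is bounded on $B^X_{\Lambda/2}$ uniformly in $j$, while $\Hess\rho-g_X\to0$ in $L^2$. Since $|d\eta\wedge\gamma|^2+\gamma(\nabla\eta)^2=|\nabla\eta|^2|\gamma|^2$, we obtain
$$
\int\eta^2|\gamma|^2e^{-\rho}\leq\int|\nabla\eta|^2|\gamma|^2e^{-\rho}+\eps_j,\qquad\eps_j\to0 .
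$$
But $|\nabla\eta|^2\leq\frac12\eta^2+\frac12e^{-\Lambda/2}$, and hence
$$
\limsup_j\int\eta^2|\gamma|^2e^{-\rho}\leq C\Lambda^2e^{-\Lambda/2}.
$$
If $\Lambda=\Lambda_j\to\infty$ slowly enough, then $\gamma\to0$ in every $L^2(B_R^X)$ and the stated properties of $\rho$ hold. The bound on $\nabla t$ then follows from \eqref{supbeta}. Finally, we subtract a constant from $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cone}]
Let $w=\rho+it$. Since $Tt=1$, the measure on $\pi^{-1}(B^X_{\Lambda_j})$ is the product of that of $X_j$ with $dt$. For $F\in C_c(\CC)$ we regard $F(w)$ as a compactly supported function on $M_j$, by restricting it to $\pi^{-1}(B_R^X)$ with $R$ large and fixed. The hypothesis on $\vol B_R^X$ and Lemma \ref{gauge} give
\begin{equation}\label{push}
\int_{M_j}F(w)\to\nu\int F\,d\mu_0 .
\end{equation}
For smooth $F$ they also give
\begin{equation}\label{gradF}
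|\partial F(w)|^2-\Gamma(F)(w)\to0\quad\text{in }L^1(\{r+|t|\leq R\}),\text{ for every }R .
\end{equation}
So, for $F\in C_c^\infty(\CC)$, the Sobolev quotient of $F(w)$ on $M_j$ converges to $\nu^{1-2/q}=\nu^{1/(n+1)}$ times its value on $\HH^n$. Truncations of $\cU_1$ give the first assertion.

For the second, let $d_j=d(o_j,\cdot)$, and let $\mathcal D(w)$ be the Carnot-Carath\'eodory distance from the origin of $\HH^n$. It is a continuous function of $w$, which we extend continuously to $\rho<0$. Every point of $M_j$ is reached from $o_j$ by the horizontal lift of a minimizing geodesic of $X_j$, followed by the Reeb flow. So Lemmas \ref{class} and \ref{gauge} give
\begin{equation}\label{crude}
r\leq d_j\leq r+C_R(r+|t|)^{1/2}\qquad\text{on }\{r\leq R\}.
\end{equation}
Conversely, $w$ is bounded on each $B_R(o_j)$.

We first claim that, for every $R$,
\begin{equation}\label{lower}
\limsup_j\sup_{B_R(o_j)}\left(\mathcal D(w)-d_j\right)\leq0 .
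\end{equation}
Fix $\sigma>0$. Average $d_{\HH^n}(p,\cdot)$ over $p$, with respect to a smooth $U(n)$-invariant probability density supported in $B_\sigma^{\HH^n}$. The result is a smooth $U(n)$-invariant function, hence of the form $F(w)$ with $F$ smooth. On $\{\rho\geq0\}$ it satisfies $|F-\mathcal D|\leq\sigma$ and $2\Gamma(F)\leq1$.

Consider on $M_j$ the metric $g_\eps$ of Lemma \ref{vol}, now with $\eps\geq1$ large and fixed. Its distance is at most $d$. On the $g_\eps$-ball of radius $2R+2$ about $o_j$, the functions $F(w)$ are uniformly Lipschitz. The norm of their $g_\eps$-gradient there is at most $1+C/\eps+e_j$, where $C$ is independent of $j$ and $\eps$, and $e_j=(|\nabla F(w)|-1)_+\to0$ in $L^1$ by \eqref{gradF}. Apply the segment inequality to $e_j$ and to the $g_\eps$-balls of a small radius $\delta$ about $o_j$ and $y\in B_R(o_j)$. Their volumes are bounded below by Lemma \ref{class}. We get
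$$
\limsup_j\sup_{y\in B_R(o_j)}\left[F(w(y))-F(0)-(1+C/\eps)\,d_j(y)\right]\leq C\delta .
$$
Letting $\delta\to0$, $\eps\to\infty$ and $\sigma\to0$, in this order, proves \eqref{lower}.

We prove the opposite inequality on average. By \eqref{push} and \eqref{crude}, along a subsequence
$$
\int_{M_j}d_j\,F(w)\to\nu\int\mathcal GF\,d\mu_0\qquad\text{for all }F\in C_c(\CC),
$$
where $\mathcal G\geq0$ is locally bounded and tends to $0$ at the origin. For $b,c\in C_c^\infty(\{\rho>0\})$, consider the horizontal field $Y=b(w)\nabla\rho-c(w)J\nabla\rho$. Recall that $\Delta\rho=2n$ and $\dv J\nabla\rho=0$. By Lemma \ref{gauge}, up to errors which tend to zero in $L^1$,
$$
\dv Y=2nb+2\rho(b_\rho+c_t),\qquad|Y|=\sqrt{2\rho(b^2+c^2)} .
$$
Since $|\nabla d_j|\leq1$, we have $|\int d_j\dv Y|\leq\int|Y|$. In the limit this says that $\mathcal G$ is locally Lipschitz on $\{\rho>0\}$, with $2\Gamma(\mathcal G)\leq1$. A minimizing geodesic of $\HH^n$ from the origin to a point with $z\neq0$ meets $\{z=0\}$ only at the origin. Integrating along it gives $\mathcal G\leq\mathcal D$.

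Together with \eqref{lower}, this shows that $\int|d_j-\mathcal D(w)|F(w)\to0$ for every nonnegative $F\in C_c(\CC)$. Since $\mu_0(\{\mathcal D=1\})=0$, \eqref{push} yields
$$
\vol B_1(o_j)\to\nu\,\mu_0(\{\mathcal D<1\})=\nu\vol B_1^{\HH^n}.
$$
The limit does not depend on the subsequence, so the proof is complete.
\end{proof}

\section{Proof of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{teo1}}
If $M$ belongs to no class $\cM(a)$, then Lemma \ref{vol} gives $\AVR(M)=0=\Sob_\theta(M)$. So we assume that the Reeb flow is free and proper, with $a:=\AVR(X)\in(0,1]$. We write $\Sob=\Sob_\theta(M)$, which is positive by Lemma \ref{class}.

\subsection*{Volume ratio and upper bound}
For any $o\in M$ and any $R_j\to\infty$, the pointed manifolds $(M,R_j^{-2}\theta,o)$ satisfy the hypothesis of Proposition \ref{cone} with $\nu=a$. Hence $\AVR(M)$ exists, and
\begin{equation}\label{upper}
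\AVR(M)=\AVR(X)=a,\qquad\Sob\leq a^{\frac1{n+1}}\Sob(\HH^n).
\end{equation}

\subsection*{Lower bound}
We may assume $\Sob<\Sob(\HH^n)$, since otherwise there is nothing to prove. Let $\delta_j\to0$ and $\theta_j=\delta_j^2\theta$. By \cite{GW} there is a smooth function $r_j\geq0$ which is $2$-Lipschitz for $g_{\theta_j}$ and differs from the $g_{\theta_j}$-distance to $o$ by at most $\delta_j$. On $(M,\theta_j)$ put $k_j=e^{-r_j}$ and
$$
\Sob_j=\inf_{0\not\equiv u\in\mathcal D^{1,2}(M)}\frac{\int_M|\partial u|^2}{\left(\int_Mk_j|u|^q\right)^{2/q}} .
$$
Since $k_j\leq1$ and $k_j\to1$ uniformly on compact subsets of $M$, scale invariance gives $\Sob_j\to\Sob$. In particular $0<\Sob_j<\Sob(\HH^n)$ for large $j$.

For such $j$ the infimum is attained, by the usual concentration-compactness argument, which we recall. Let $v_l$ be a minimizing sequence with $\int k_j|v_l|^q=1$. We may assume that it converges to some $v$ weakly, almost everywhere and in $L^2_{\rm loc}$. By Darboux's theorem, each point has a chart in which $\theta_j$ is the standard contact form of $\HH^n$, and we can arrange that the horizontal metrics agree at that point. So the Sobolev constant of a small neighbourhood is as close to $\Sob(\HH^n)$ as we wish. Since $k_j\to0$ at infinity, a finite partition of unity gives
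$$
\liminf_l\left[\int|\partial(v_l-v)|^2-\Sob(\HH^n)\Big(\int k_j|v_l-v|^q\Big)^{2/q}\right]\geq0 .
$$
With $b=\int k_j|v|^q\in[0,1]$, the Brezis-Lieb lemma yields
$$
\Sob_j\geq\Sob_j\,b^{2/q}+\Sob(\HH^n)(1-b)^{2/q},
$$
which forces $b=1$. Thus $|v|$ is a minimizer.

A multiple $u_j$ of this minimizer solves \eqref{eqk} with $k=k_j$. It is smooth and positive by the regularity theory of \cite[Section 5]{JL0}. Testing the equation with $u_j$ and using the Sobolev inequality, we find
\begin{equation}\label{Sj}
\Sob_j=n^2\Big(\int k_ju_j^q\Big)^{\frac1{n+1}},\qquad\int u_j^q\leq\Big(\frac{\Sob_j}{\Sob}\Big)^{q/2}\int k_ju_j^q .
\end{equation}
Hence $\int u_j^q$ is bounded and $\int(1-k_j)u_j^q\to0$.

By Lemma \ref{local}, $u_j$ tends to zero at infinity. It therefore has a maximum, which we write as $\ell_j^{-n}$, at some point $x_j$. Let $M_j=(M,\ell_j^{-2}\theta_j)$, and replace $u_j$ by $\ell_j^nu_j$. This preserves \eqref{eqk} and the integrals in \eqref{Sj}. On $M_j$,
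$$
u_j\leq u_j(x_j)=1,\qquad|\nabla\kappa_j|\leq2\ell_j,\qquad|T\kappa_j|\leq2\ell_j^2 .
$$

We claim that $\ell_j\to0$. By the Harnack inequality, $u_j\geq c$ on $B_1(x_j)\subset M_j$, so $\int_{B_1(x_j)}(1-k_j)\to0$. Fix $\sigma\in(0,1)$. For large $j$ the set $\{r_j\leq\sigma\}$ then has volume at least $\frac12\vol B_1(x_j)\geq c$ in $M_j$. On the other hand, this set lies in a $g_{\theta_j}$-ball of radius $2\sigma$. By Bishop's inequality its volume in $M_j$ is at most $C\sigma^{2n+1}\ell_j^{-2n-2}$. As $\sigma$ is arbitrary, the claim follows.

Consequently $k_j(x_j)\to1$, and all the hypotheses of Proposition \ref{energy} hold. By \eqref{Sj} and \eqref{SH},
$$
\Sob=\lim_j\Sob_j\geq n^2(a\,\mathcal E_n)^{\frac1{n+1}}=a^{\frac1{n+1}}\Sob(\HH^n).
$$
Together with \eqref{upper}, this proves \eqref{main}.

\subsection*{Rigidity}
In view of \eqref{twosided}, this part is essentially \cite[Corollary 1.6]{CMRW}. We give a short direct proof. Suppose that $\Sob$ is attained. As above, after rescaling there is a smooth positive solution $u\in L^q$ of \eqref{yam} with maximum $1$. Apply Lemmas \ref{Qzero} and \ref{coord} to the constant sequence, with $k=1$. All the terms $o(1)$ then vanish identically. Thus $D_{\alpha\beta}=E_{\alpha\bar\beta}=0$, $\Psi=A$, $\rho_0=0$ and $\rho_\alpha=-\overline Wf_\alpha/A$. Differentiating with the help of \eqref{dW}, we get
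$$
\rho_{\alpha\beta}=-\frac{\overline W}AD_{\alpha\beta}=0,\qquad\rho_{\alpha\bar\beta}=\frac{\overline Wg}A\,\delta_{\alpha\bar\beta}=\delta_{\alpha\bar\beta}.
$$
So $\Hess\rho=g_X$ on the complete manifold $X$, and $X$ is flat $\CC^n$ by Tashiro's theorem \cite{Tas}. Any two primitives of $\Omega$ on $\CC^n$ differ by an exact form. Hence, in a suitable trivialization of $M=\CC^n\times\RR$, the form $\theta$ is the standard one, and $M$ is CR isometric to $\HH^n$. \qed

\subsection{Proof of Theorem \ref{teo2}}
The equivalence and the formula $\AVR(M)=\AVR(X)$ follow from Lemma \ref{vol} and \eqref{upper}. The bundle $M\to X$ is trivial because its group is $\RR$. If $\AVR(M)=1$, then $X$ is flat $\CC^n$ by the equality case of the Bishop-Gromov theorem, and we conclude as in the previous paragraph. \qed

\subsection{Proof of Corollary \ref{cor1}}
In each case $M$ is diffeomorphic to $X\times\RR$, and
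$$
\AVR(X)=\left(\Sob_\theta(M)/\Sob(\HH^n)\right)^{n+1}.
$$
Part i) follows from Theorem \ref{teo2}. Part ii) follows from the bound $|\pi_1(X)|\leq1/\AVR(X)$ of \cite{And1}. If $\AVR(X)$ is close enough to $1$, depending only on $n$, then $X$ is diffeomorphic to $\RR^{2n}$ by \cite[Appendix 1]{CC1}.

If the volume estimate in iii) failed for some $\sigma$, rescaling would give pointed manifolds $(M_j,o_j)$ with $\AVR(X_j)\to1$ and $|\vol B_1(o_j)/\vol B_1^{\HH^n}-1|>\sigma$. By the Bishop-Gromov theorem on $X_j$, Proposition \ref{cone} applies with $\nu=1$. This is a contradiction. \qed

\subsection{Proof of Corollary \ref{cor2}}
We have $Y_\theta(M)\geq b_n\Sob_\theta(M)$, with equality when $R_\theta=0$. So the inequality and its equality case follow from \eqref{main}. By \cite[Lemma 3.1]{And2}, a complete Ricci-flat manifold whose asymptotic volume ratio is close enough to $1$, depending only on the dimension, is Euclidean. The last assertion thus follows from Theorem \ref{teo2}. \qed

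\end{document}
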